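\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}
\allowdisplaybreaks

\title[Minimizing movements in arbitrary codimension]
{Minimizing movements for mean curvature flow in arbitrary codimension:
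Convergence to varifold solutions and consistency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The minimizing movement scheme of Almgren--Taylor--Wang and
Luckhaus--Sturzenhecker makes sense for $k$-dimensional cycles mod~$2$ in $\R^n$,
but its limit has so far been identified only for $k=n-1$. We treat all
$1\le k<n$. First, we show that, globally in time and without any assumption on
the convergence of the areas, every limit is a De~Giorgi type varifold solution
of mean curvature flow and carries an integral Brakke flow. Second, we prove a
weak-strong uniqueness principle for such solutions, which needs no orientation.
Consequently, the scheme started from any smooth closed submanifold converges to
the classical flow as long as the latter is smooth and embedded.
\end{abstract}

\maketitle

\section{Introduction}

The implicit time discretization of Almgren, Taylor, and Wang \cite{ATW} and of
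Luckhaus and Sturzenhecker \cite{LS} is one of the basic ways to continue mean
curvature flow through singularities. In a time step of length $h$, one minimizes
the area plus $1/h$ times the volume swept out, where the volume is weighted by
the distance to the previous surface. The limits as $h\downarrow0$ are called flat
flows. They are a central example of De~Giorgi's minimizing movements \cite{DG}.

For hypersurfaces, flat flows are well understood. They agree with the classical
solution as long as it exists \cite{ATW}, and they are compatible with the level
set flow \cite{Cha}. For a long time, they were known to solve the equation weakly
only under an energy convergence assumption \cite{LS}, which can be verified for
mean convex data \cite{DPL}. Laux and Poiatti obtained unconditional convergence
for a modified scheme (see the account in \cite{ADMS}). Very recently, De~Gennaro
and Stuvard \cite{DGS} showed that every flat flow of the original scheme carries a
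Brakke flow and is a generalized BV solution.

\medskip

The prescription ``area plus weighted swept volume'' is meaningful in any
codimension. Yet for $k\le n-2$ we know of no result that identifies its limit,
not even for a smooth closed curve in $\R^3$ and a short time. Weak solutions in
higher codimension have been obtained by other means: Brakke's construction
\cite{Bra}, elliptic regularization \cite{Ilm}, level sets \cite{AS}, and, in
codimension two, the Ginzburg--Landau equation \cite{BOS}. We also mention the
thresholding scheme for filaments \cite{LY} and Cheng's discrete mass reducing
flow of currents \cite{Che}, which is based on a different functional.

The difficulty is that the usual tools are missing. One can no longer compare
solutions by taking unions and intersections of sets. The swept region is not
determined by the two surfaces, but solves a Plateau problem with a degenerate
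weight. Hence the Euler--Lagrange equation does not express the mean curvature by
a signed distance.

\medskip

In the present work, we identify the limit in every dimension and codimension.
Our starting point is an idea of Hensel and Laux \cite{HL}, which they applied to
the Allen--Cahn equation in codimension one. They describe the flow by a single
energy-dissipation inequality in the spirit of De~Giorgi, and they define the
speed with respect to the limit of the area measures instead of the area of the
limit. Such a formulation needs only one-sided estimates and is insensitive to a
loss of area. Still, a relative entropy shows that it determines the evolution
before the first singularity.

One-sided estimates are exactly what the scheme provides in higher codimension.
Let $\rho$ be the distance to the previous surface. A cutting argument shows that
the penalization dominates $\frac1{2h}\int\rho^2$, integrated over the new surface,
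with the sharp constant. The main task is to show that $\rho/h$ bounds the speed,
again with the sharp constant. To this end we construct a Lipschitz map which,
outside a negligible set, projects onto the previous surface almost along
shortest segments. The same map allows us to localize the energy-dissipation
inequality, and this yields Brakke's inequality. A passage from De~Giorgi's to
Brakke's inequality by localization was carried out for thresholding by Laux and
Otto \cite{LO}.

\medskip

The second part of the paper concerns uniqueness. The relative entropies of
\cite{JS,FHLS,HL} subtract from the area the integral of a calibrating form, and
so they require an orientation. We replace this integral by the volume enclosed
by a codimension-one image of the cycle. The construction applies to
non-orientable submanifolds as well.

\section{Main results}

Fix integers $1\le k<n$. By an \emph{$m$-chain} we mean a compactly supported flat
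$m$-chain mod~$2$ of finite mass in $\R^n$. By \cite{Fle}, such a chain is an
$m$-rectifiable set $A$ of finite measure, and the sum of two chains is their
symmetric difference. We write $\|A\|=\Hm^m\llcorner A$ and $\M(A)=\Hm^m(A)$. A
\emph{cycle} is a $k$-chain without boundary, and a \emph{filling} of $Z$ is a chain
$Q$ with $\p Q=Z$. For cycles $T$ and $S\neq0$, let
\[
\F(T,S):=\inf_{\p Q=T+S}\M(Q),\qquad
\D(T,S):=\inf_{\p Q=T+S}\int\dist(x,\spt S)\,d\|Q\|,
\]
where the first definition is also used for $S=0$. A cycle is \emph{admissible} if,
for some $N$ and all $r\in(0,1]$, its support can be covered by $Nr^{-k}$ balls of
radius $r$. For instance, Lipschitz images of closed $k$-manifolds are admissible.
Given an admissible $T_0$ and $h\in(0,1]$, the scheme selects
\begin{equation}\label{eq:scheme}
T_j\in\operatorname{argmin}\Big\{\M(T)+\frac1h\D(T,T_{j-1}):\ T\text{ a cycle}\Big\},
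\qquad T^h(t):=T_{\lceil t/h\rceil},
\end{equation}
with $T_j:=0$ if $T_{j-1}=0$. For $k=n-1$, cycles are the boundaries of bounded sets
of finite perimeter, and the filling is the symmetric difference of the two sets.
In this case \eqref{eq:scheme} is precisely the scheme of \cite{ATW,LS}.

The following definition adapts \cite[Definition~1]{HL}. As there is no phase
indicator function, the transport equation becomes a bound on the swept volume.

\begin{definition}[De~Giorgi type varifold solutions in arbitrary codimension]
\label{def:sol}
Let $(T(t))_{t\ge0}$ be cycles and let $(\mu_t)_{t\ge0}$ be a measurable family of
finite Radon measures. Assume that for a.e.\ $t$, $\mu_t$ is the weight of a
rectifiable $k$-varifold, with tangent planes $\tau$, and write $\mu=\mu_t\,dt$. We
call $(T,\mu)$ a \emph{De~Giorgi type varifold solution} if the following holds.
\begin{itemize}
\item (Speed) There is $0\le V\in L^2(\mu)$ such that, for all $0\le s<t$, the cycle
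$T(s)+T(t)$ has a filling $R$ with
\begin{equation}\label{eq:speed}
\|R\|\le\int_s^tV(\cdot,t')\,\mu_{t'}\,dt'\quad\text{as measures on }\R^n.
\end{equation}
\item (Mean curvature) There is $H\in L^2(\mu;\R^n)$ with
$\int\dv_\tau X\,d\mu=-\int H\cdot X\,d\mu$ for all
$X\in C_c^1(\R^n\times[0,\infty);\R^n)$.
\item (De~Giorgi's inequality) For all $t>0$,
\begin{equation}\label{eq:DG}
\mu_t(\R^n)+\frac12\int_0^t\!\!\int V^2\,d\mu+\frac12\int_0^t\!\!\int|H|^2\,d\mu
\le\mu_0(\R^n).
\end{equation}
\item (Compatibility) $\|T(t)\|\le\mu_t$ for all $t\ge0$.
\end{itemize}
\end{definition}

\begin{theorem}[Convergence of the scheme]\label{thm:conv}
Let $T_0$ be admissible. Then the scheme \eqref{eq:scheme} is well defined. For any
choice of minimizers, every sequence $h\downarrow0$ has a subsequence along which
\[
\F(T^h(t),T(t))\to0\ \text{ locally uniformly in }t,\qquad
\|T^h(t)\|\overset{*}{\rightharpoonup}\mu_t\ \text{ for all }t\ge0,
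\]
and the limit has the following properties.
\begin{enumerate}
\item[(i)] The pair $(T,\mu)$ is a De~Giorgi type varifold solution with $T(0)=T_0$
and $\mu_0=\|T_0\|$. For a.e.\ $t$, $\mu_t$ has integer multiplicity.
\item[(ii)] It is a Brakke flow: for all $0\le s<t$ and all
$0\le\phi\in C_c^2(\R^n\times[0,\infty))$,
\[
\int\phi(\cdot,t)\,d\mu_t-\int\phi(\cdot,s)\,d\mu_s
\le\int_s^t\!\!\int\big(-\phi|H|^2+\nabla\phi\cdot H+\p_t\phi\big)\,d\mu.
\]
\end{enumerate}
\end{theorem}

We now turn to uniqueness. A \emph{classical solution} is a family
$\Sigma_t=F(M,t)$, $t\in[0,t_*]$, where $M$ is a closed $k$-manifold, $F$ is smooth,
each $F(\cdot,t)$ is an embedding, and $\p_tF=\mathbf H$ is the mean curvature
vector. We do not assume $M$ to be connected or orientable. In
Section~\ref{sec:uniq} we construct functionals $\Xi_t$ on cycles with
$\Xi_t(\Sigma_t)=\Hm^k(\Sigma_t)$ such that the relative entropy satisfies
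\begin{equation}\label{eq:E}
\E(t):=\mu_t(\R^n)-\Xi_t(T(t))\ge\big(\mu_t-\|T(t)\|\big)(\R^n)
+\int\min\{1,\dist^2(\cdot,\Sigma_t)\}\,d\|T(t)\|.
\end{equation}

\begin{theorem}[Weak-strong uniqueness and stability]\label{thm:uniq}
Let $(\Sigma_t)_{t\in[0,t_*]}$ be a classical solution. There is $C=C(F)$ such that
every De~Giorgi type varifold solution satisfies $\E(t)\le e^{Ct}\E(0)$ for all
$t\in[0,t_*]$. If $T(0)=\Sigma_0$ and $\mu_0=\|\Sigma_0\|$, then $T(t)=\Sigma_t$ and
$\mu_t=\|\Sigma_t\|$ for all $t\in[0,t_*]$.
\end{theorem}

\begin{corollary}[Consistency]\label{cor}
If $T_0=\Sigma_0$ for a classical solution on $[0,t_*]$, then for any choice of
minimizers
\[
\lim_{h\downarrow0}\ \sup_{0\le t\le t_*}
\Big(\F(T^h(t),\Sigma_t)+\big|\M(T^h(t))-\Hm^k(\Sigma_t)\big|\Big)=0.
\]
\end{corollary}

\begin{rem}
For $k=n-1$, consistency is due to \cite{ATW} and Brakke's inequality to
\cite{DGS}. Our contribution is the range $k\le n-2$. The coefficients mod~$2$ are
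used in an essential way: nearby sheets cancel, which gives universal density
bounds and multiplicity one at each step. We make no claim about the analogous
scheme with integer coefficients, and we do not obtain a rate of convergence.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:exist} analyzes a single time step and proves
Theorem~\ref{thm:conv}(i). Section~\ref{sec:uniq} contains the proofs of
Theorem~\ref{thm:uniq} and Corollary~\ref{cor}. In Section~\ref{sec:brakke} we
prove Theorem~\ref{thm:conv}(ii).

\section{Existence of De~Giorgi type varifold solutions by minimizing movements}
\label{sec:exist}

Constants $c,C$ depend only on $n$. Constants $C_*$ may also depend on $T_0$ and on
test functions, but not on $h$ or $j$. We fix a closed ball $K\supset\spt T_0$.

We use the following facts on chains mod~$2$; see \cite{Fle},
\cite[4.2.26]{Fed}, and \cite{Whi}. The chains in $K$ with bounded
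$\M(A)+\M(\p A)$ form a compact set in the flat topology, and
$A\mapsto\int f\,d\|A\|$ is lower semicontinuous for continuous $f\ge0$. On cycles in
$K$, the flat topology is that of $\F$. For Lipschitz $\phi$ and a.e.\ $\lambda$,
\[
\p(A\llcorner\{\phi>\lambda\})=(\p A)\llcorner\{\phi>\lambda\}+\langle A,\phi,\lambda\rangle,
\qquad\int\M\langle A,\phi,\lambda\rangle\,d\lambda=\int|\nabla^A\phi|\,d\|A\|.
\]
For a cycle $T$ and Lipschitz maps $\varphi,\psi$, the affine homotopy gives a
filling $[\varphi,\psi]T$ of $\varphi_\#T+\psi_\#T$ with
\begin{equation}\label{eq:hom}
\int f\,d\|[\varphi,\psi]T\|\le\int_0^1\!\!\int
f\big((1-\theta)\varphi+\theta\psi\big)\,|\varphi-\psi|\,L^k\,d\|T\|\,d\theta
\qquad(f\ge0),
\end{equation}
where $L(x)$ is the larger of the two local Lipschitz constants at $x$. Finally, an
$(m-1)$-dimensional boundary $Z$ in a closed ball of radius $r$ has fillings in
that ball whose masses are at most, respectively,
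\begin{equation}\label{eq:fill}
r\M(Z),\qquad C\M(Z)^{\frac m{m-1}}\ \ (m\ge2),\qquad
C\big(\sigma\M(Z)+r^n\sigma^{m-n}\big)\ \ (0<\sigma\le r).
\end{equation}
The first two are the cone and isoperimetric inequalities. For the third, deform
$Z$ onto a grid of size $\sigma$, fill the result within the $m$-skeleton, and
retract onto the ball. Mod~$2$, each of the $C(r/\sigma)^n$ faces is used at most
once.

We say that $S$ is \emph{$\kappa$-flat} in a ball if, in that ball, $\spt S$ coincides
with the graph of a $\kappa$-Lipschitz map over a $k$-plane. Besides the monotonicity
formula \cite[\S17]{Sim}, we need two theorems of Allard \cite{All}; see also
\cite[24.2, 42.7]{Sim}. First, integral varifolds with locally bounded mass and first
variation subconverge to an integral varifold. Second, for each $\kappa>0$ there is
$\eta>0$ such that, if $x\in\spt S$, $\|S\|(B_s(x))\le(1+\eta)\omega_ks^k$, and the mean
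curvature of $S$ is at most $\eta/s$, then $S$ is $\kappa$-flat in $B_{\eta s}(x)$.

We begin with a variant of a classical argument for upper density bounds.

\begin{lemma}\label{lem:upper}
Let $A$ be an $m$-chain with $1\le m\le n$, let $\beta\ge0$, and put
$a(s):=\|A\|(B_s(x))$. Suppose that for a.e.\ $s\in(r,2r)$, the boundary
$Z_s:=\p(A\llcorner B_s(x))$ satisfies $\M(Z_s)\le2a'(s)+\beta$, and each of its fillings in
$\overline{B}_s(x)$ has mass at least $a(s)/3$. Then $a(r)\le C(r^m+r\beta)$.
\end{lemma}

\begin{proof}
We may assume $m<n$ and $r=1$. By \eqref{eq:fill},
$a\le C_1(\sigma(a'+\beta)+\sigma^{m-n})$ a.e.\ on $(1,2)$ for all $\sigma\in(0,1]$. If
$a(1)\ge4C_1(1+\beta)$, we may choose $\sigma=(4C_1/a(s))^{1/(n-m)}$ and obtain
$a\le2C_1\sigma a'$. Thus $(a^{-1/(n-m)})'\le-c$. Since $a$ is monotone, integration over
$(1,2)$ gives $a(1)\le C$.
\end{proof}

The next proposition collects the properties of one step. The distance and density
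estimates are the counterparts of those in \cite{ATW,LS}.

\begin{proposition}[One time step]\label{prop:step}
Let $S\ne0$ be an admissible cycle in $K$ and $\rho:=\dist(\cdot,\spt S)$. Then
$\M+\frac1h\D(\cdot,S)$ has a minimizer. Every minimizer $T$ is admissible and
supported in $K$, and $D:=\D(T,S)$ is attained by a filling $Q$ in $K$. For
Lipschitz $\phi\ge0$,
\begin{equation}\label{eq:cut}
\int\phi\,d\|T\|\le\int\phi\,d\|S\|+\int|\nabla^Q\phi|\,d\|Q\|.
\end{equation}
Moreover, $T$ has a generalized mean curvature $H_T$, and
\begin{gather}
|H_T|\le\rho/h,\qquad\int\rho^2\,d\|T\|\le2D,\label{eq:H}\\
\rho\le C\sqrt h\ \text{ on }\spt Q\cup\spt T,\qquad
\|Q\|(B_{\rho(x)/4}(x))\le C\rho(x)^{k+1}\ \text{ for }x\notin\spt S.\label{eq:Q}
\end{gather}
For $x\in\spt T$, $r\le\sqrt h$, and $(k+1)$-chains $R$ in $\overline B_{\sqrt h}(x)$,
\begin{gather}
\M(T)\le\M(T+\p R)+Ch^{-1/2}\M(R),\label{eq:almost}\\
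cr^k\le\|T\|(B_r(x))\le Cr^k.\label{eq:dens}
\end{gather}
\end{proposition}

\begin{proof}
\step{Step 1: Existence.}
The nearest point retraction onto $K$ is $1$-Lipschitz, fixes $S$, and does not
increase $\rho$. It strictly decreases the mass of any cycle not supported in $K$.
Hence we may restrict all chains to $K$. The inequality
\begin{equation}\label{eq:tri}
\D(T+\p R,S)\le\D(T,S)+\int\rho\,d\|R\|
\end{equation}
shows that $\D(\cdot,S)$ is $\F$-continuous there, so minimizers exist.

Given a minimizer $T$ and $\eta\in(0,1)$, let $Q^\eta$ minimize
$\int(\rho+\eta)\,d\|Q\|$ among the fillings of $T+S$ in $K$. For $x\notin\spt S$, the
weight varies by a factor of at most $3$ on $B_{\rho(x)/2}(x)$. Lemma~\ref{lem:upper}
gives
\[
\|Q^\eta\|(B_{\rho(x)/4}(x))\le C\rho(x)^{k+1}+C\rho(x)\|T\|(B_{\rho(x)/2}(x)).
\]
For $s\le1$, a maximal $s/8$-separated subset of $\{s/2<\rho\le s\}$ has at most
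$CNs^{-k}$ points. The corresponding balls $B_{\rho(x)/4}(x)$ cover this layer, and
their doubles have bounded overlap. We sum over dyadic $s$ and use
$\Hm^{k+1}(\spt S)=0$. On $\{\rho>1\}$ the mass is bounded by the weighted mass. Thus
$\M(Q^\eta)$ is bounded uniformly in $\eta$, and any limit point $Q$ as
$\eta\downarrow0$ attains $D$.

\step{Step 2: Cutting.}
Let $\phi$ be Lipschitz and $U=\{\phi>\lambda\}$. For a.e.\ $\lambda$, the cycle
\[
S+\p(Q\llcorner U^c)=T\llcorner U^c+S\llcorner U+\langle Q,\phi,\lambda\rangle
\]
is a competitor. Therefore
\begin{equation}\label{eq:cutU}
\|T\|(U)+\frac1h\int_U\rho\,d\|Q\|\le\|S\|(U)+\M\langle Q,\phi,\lambda\rangle.
\end{equation}
Integration over $\lambda>0$ gives \eqref{eq:cut}. The choice $\phi=\rho^2/2$ gives the
second estimate in \eqref{eq:H}. For the first, compare $T$ with
$(\id+\theta X)_\#T$ and let $\theta\to0$. By \eqref{eq:tri} and \eqref{eq:hom}, we find
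$|\int\dv_\tau X\,d\|T\||\le\frac1h\int\rho|X|\,d\|T\|$.

\step{Step 3: Estimates for $Q$.}
Let $\ell:=\rho(x)>0$ and $q(s):=\|Q\|(B_s(x))$. For a.e.\ $s<\ell/2$,
\eqref{eq:cutU} yields
\[
\|T\|(B_s(x))+\frac\ell{2h}q(s)\le q'(s),
\]
and hence $\M(\p(Q\llcorner B_s(x)))\le2q'(s)$. Lemma~\ref{lem:upper} with $\beta=0$ gives
$q(\ell/4)\le C\ell^{k+1}$. Now let $x\in\spt Q$, so that $q>0$. The optimality of $Q$
and the isoperimetric inequality give $q\le C(q')^{(k+1)/k}$, so
$q(\ell/8)\ge c\ell^{k+1}$. On the other hand,
$q(\ell/4)\ge e^{\ell^2/(16h)}q(\ell/8)$. Thus $\ell^2\le Ch$. Since
$\spt T\subset\spt Q\cup\spt S$, this proves \eqref{eq:Q}.

\step{Step 4: Estimates for $T$.}
Inequality \eqref{eq:almost} follows from \eqref{eq:tri} and \eqref{eq:Q}. Since
$|H_T|\le Ch^{-1/2}$, the monotonicity formula gives the lower bound in
\eqref{eq:dens}. In particular, $T$ is admissible. For the upper bound, let
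$a(s)=\|T\|(B_s(x))$, and let $A$ be a filling of $\p(T\llcorner B_s(x))$ in
$\overline B_s(x)$. We apply \eqref{eq:almost} to the cone over $T\llcorner B_s(x)+A$.
For $s\le c\sqrt h$ this gives $a\le\M(A)+\frac12(a+\M(A))$. We conclude by
Lemma~\ref{lem:upper} and a covering argument.
\end{proof}

If $\spt S$ can be covered by $Ns^{-k}$ balls of radius $s$ for all $s\le\sqrt h$, we
may sum \eqref{eq:Q} over the balls of Step~1 and obtain
\begin{equation}\label{eq:MQ}
\M(Q)\le CNr+D/r\qquad\text{for }r\le\sqrt h.
\end{equation}
If $S$ is itself a minimizer, \eqref{eq:dens} allows us to take $N=C\M(S)$. In that
case the same summation, restricted to a ball, gives
\begin{equation}\label{eq:Qball}
\|Q\|(B_r(x))\le Cr^{k+1}\qquad\text{for }x\in\spt S,\ r\le\sqrt h.
\end{equation}

Minimizers may be singular. The following lemma shows that at most points they are
flat on a scale that is much larger than $h$.

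\begin{lemma}\label{lem:flat}
For each $\kappa\in(0,1)$ there is $\delta=\delta(\kappa,n)\in(0,1)$ with the following
property. If $S$ is a minimizer as in Proposition~\ref{prop:step}, then the points
$x\in\spt S$ for which $S$ is not $\kappa$-flat in $B_{\delta\sqrt h}(x)$ form a set of
$\|S\|$-measure at most $\kappa\M(S)$.
\end{lemma}

\begin{proof}
We rescale to $h=1$. By \eqref{eq:dens}, $\spt S$ is covered by $C\M(S)$ balls of
radius $1/4$ centered on it. It therefore suffices to consider minimizers $S_i$ with
$0\in\spt S_i$ and numbers $\delta_i\downarrow0$, and to show that the measure of the
exceptional set in $B_{1/4}$ tends to zero along a subsequence. We may assume that
$S_i$ converges in $B_1$ to an integral varifold with weight $\nu$.

Let $x$ be a point at which $\nu$ has a tangent plane $P$ with multiplicity $\vartheta$.
We claim that $\vartheta=1$. Fix $\beta\in(0,1)$. For small $s$ and large $i$, the lower
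density bound forces $\spt S_i\cap B_s(x)$ to lie within distance $\beta s$ of $x+P$.
Let $\chi$ be a smooth cutoff for $B_{(1-\beta)s}(x)$ in $B_s(x)$ with
$|\nabla\chi|\le2/(\beta s)$, and let $\varphi(y)=y-\chi(y)P^\perp(y-x)$. Then
$|\nabla\varphi|\le C$ on $\spt S_i$. The image of $S_i\llcorner B_{(1-\beta)s}(x)$ is a
subset of a $k$-disk of radius $s$, so its mass is at most $\omega_ks^k$. We use
\eqref{eq:almost} with $R=[\id,\varphi]S_i$ and let $i\to\infty$:
\[
\nu(B_s(x))\le\omega_ks^k+C\nu\big(\overline B_s(x)\setminus B_{(1-\beta)s}(x)\big)
+Cs\,\nu(\overline B_s(x)).
\]
Letting $s\downarrow0$ gives $\vartheta\le1+C\beta\vartheta$, and the claim follows.

By Allard's regularity theorem, $\nu$-a.e.\ point thus has a neighborhood that is
free of exceptional points for all large $i$. Finitely many of these neighborhoods
cover $\overline B_{1/4}$ up to a compact set of arbitrarily small $\nu$-measure. The
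upper semicontinuity of the measure of compact sets concludes the proof.
\end{proof}

We can now construct the map on which the sharp estimates rest. For the $j$-th step,
with $T_{j-1}\ne0$, we write $S=T_{j-1}$ and $T=T_j$, and we use $\rho$, $Q$, $D$ as in
Proposition~\ref{prop:step}, adding the index $j$ when needed. Errors will be measured
in terms of
\[
\Delta:=h\M(S)+D/h.
\]

\begin{proposition}[An almost nearest point projection]\label{prop:proj}
For each $\eps\in(0,1)$ there is $h_0=h_0(\eps,n)\in(0,\eps^2]$ such that for $h\le h_0$
and $j\ge2$ the following holds. There are numbers $r\in[h/\eps,\eps]$ and
$\kappa\in(0,\eps h^2/r^2]$, an open set $A\subset\{\rho<r\}$, and a map
$\Psi\colon\R^n\to\R^n$ with these properties.
\begin{enumerate}
\item[(a)] $\Lip\Psi\le C$, $\Psi(K)\subset K$, $|\Psi-\id|\le(1+\kappa)\rho$, and
$\Psi=\id$ on $\{\rho\ge2r\}$.
\item[(b)] $\Psi(A)\subset\spt S$. Locally in $A$, and in suitable orthogonal coordinates
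$x=(x',x'')\in\R^k\times\R^{n-k}$, we have $\Psi(x)=(x',u(x'))$ with $\Lip u\le\kappa$.
\item[(c)] With $A':=\{\rho\le3r\}\setminus A$,
\[
r^2\|T\|(A')+r\|Q\|(A')\le C\eps h\Delta,\qquad
r\|T\|(A^c)+\|Q\|(A^c)\le C\eps\Delta.
\]
\end{enumerate}
\end{proposition}

Note that (a) gives $\Psi_\#S=S$ and $|\Psi-\id|\le4r$. By (b),
$\Psi_\#(Q\llcorner A)=0$, since its support is $k$-dimensional. Hence
\begin{equation}\label{eq:PsiQ}
\M(\Psi_\#Q)\le C\eps\Delta.
\end{equation}

\begin{proof}
Let $m=\lceil1/\eps\rceil$, $\Gamma=4^m/\eps$, and $\kappa=\eps/\Gamma^2$. The layers
$Z=\{r\le\rho\le3r\}$ with $r=4^ih/\eps$, $1\le i\le m$, are disjoint. By \eqref{eq:H}, one of
them satisfies
\begin{equation}\label{eq:pigeon}
\int_Z\rho^2\,d\|T\|+\int_Z\rho\,d\|Q\|\le3\eps D.
\end{equation}
We fix this $r$, so that $r\le\Gamma h$. Let $\delta$ be given by Lemma~\ref{lem:flat},
and consider a grid of open cubes of diameter $\delta\sqrt h/2$. By averaging over
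translations, we can arrange that the $3r$-neighborhood of the faces has
$\|S\|$-measure at most $Cr\M(S)/(\delta\sqrt h)$. We choose $h_0$ so small that this is
at most $\kappa\M(S)$, that $8r<\delta\sqrt h$, and that $r\le\eps$.

Call a cube good if it contains a point $x_0\in\spt S$ such that $S$ is $\kappa$-flat in
$B_{\delta\sqrt h}(x_0)$. Let $G$ be the union of the good cubes. By Lemma~\ref{lem:flat},
the $3r$-neighborhood of $G^c$ has $\|S\|$-measure at most $2\kappa\M(S)$. On a good
cube, let $\Pi(x)=(x',u(x'))$ be the projection onto the corresponding graph. If $x$
lies in this cube and $\rho(x)\le2r$, the points of $\spt S$ nearest to $x$ belong to
the graph. Hence $|\Pi(x)-x|\le(1+\kappa)\rho(x)$ and $\Pi(x)\in\spt S$. We set
\[
\Psi:=\id+\min\big\{1,\dist(\cdot,G^c)/r,(2-\rho/r)_+\big\}\,(\Pi-\id),\qquad
A:=\{\rho<r,\ \dist(\cdot,G^c)>r\},
\]
with $\Psi=\id$ outside $G$. Then (a) and (b) hold.

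For (c), take a maximal $r$-separated set of points $y_i\in\spt S$ with
$\dist(y_i,G^c)\le2r$. The balls $B_{2r}(y_i)$ cover $\{\rho<r\}\setminus A$. The balls
$B_{r/2}(y_i)$ are disjoint, so by \eqref{eq:dens} for $S$ there are at most
$C\kappa\M(S)r^{-k}$ of them. By \eqref{eq:dens} for $T$ and by \eqref{eq:Qball}, the set
$\{\rho<r\}\setminus A$ contributes at most $C\kappa r^2\M(S)\le C\eps h^2\M(S)$ to the
first estimate in (c). The rest of $A'$ is controlled by \eqref{eq:pigeon}. The second
estimate follows from the first and from
$r\|T\|(\{\rho\ge r\})+\|Q\|(\{\rho\ge r\})\le3D/r\le3\eps D/h$.
\end{proof}

From now on, $\eps=\eps_h\to0$ is chosen so slowly that $h\le h_0(\eps_h,n)$ for all
small $h$. After extinction, all quantities are set to zero.

\begin{proof}[Proof of Theorem~\ref{thm:conv}(i)]
\step{Step 1: Compactness.}
By Proposition~\ref{prop:step}, the scheme is well defined and stays in $K$. Comparing
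$T_j$ with $T_{j-1}$ shows that the masses decrease and that
\begin{equation}\label{eq:sum}
\sum_jD_j/h\le\M(T_0),\qquad\sum_{j\le\lceil t/h\rceil}\Delta_j\le(t+2)\M(T_0).
\end{equation}
Using \eqref{eq:MQ} with $r=\sqrt{h/(l-j)}$, we find
\begin{equation}\label{eq:holder}
\F(T_l,T_j)\le\sum_{i=j+1}^l\M(Q_i)\le C_*\sqrt{(l-j)h}.
\end{equation}
The Arzel\`a--Ascoli theorem gives the convergence of $T^h$ to an $\F$-continuous
limit $T$. Let $\mu^h_t:=\|T^h(t)\|$ and $\mu^h:=\mu_t^h\,dt$. For Lipschitz $\phi\ge0$,
\eqref{eq:cut} shows that
\[
t\mapsto\int\phi\,d\mu_t^h-\Lip(\phi)\sum_{j\le\lceil t/h\rceil}\M(Q_j)
\]
is non-increasing. The sum is non-decreasing and locally bounded. Helly's theorem,
applied to countably many $\phi$, gives $\mu^h_t\overset{*}{\rightharpoonup}\mu_t$ for all
$t$ along a subsequence. Compatibility follows from lower semicontinuity.

\step{Step 2: Mean curvature.}
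For $j=\lceil t/h\rceil$, let $V^h(\cdot,t):=\rho_j/h$ and $H^h(\cdot,t):=H_{T_j}$. By
\eqref{eq:H} and \eqref{eq:sum}, both are bounded in $L^2(\mu^h)$. Along a subsequence,
$V^h\mu^h\overset{*}{\rightharpoonup}V\mu$ and $H^h\mu^h\overset{*}{\rightharpoonup}H\mu$, and the
$L^2$ norms, also with continuous nonnegative weights, are lower semicontinuous
\cite[Theorem~5.4.4]{AGS}.

For a.e.\ $t$, Fatou's lemma gives $\liminf\int|H^h|^2\,d\mu^h_t<\infty$. By Allard's
compactness theorem, $\mu_t$ is then the weight of an integral varifold. This varifold
is determined by $\mu_t$. Hence it is the limit of $T^h(t)$ along every subsequence on
which $\int|H^h|^2\,d\mu^h_t$ stays bounded. The times at which this integral exceeds
$\Lambda$ have measure at most $C_*/\Lambda$. Therefore
$\int\dv_\tau X\,d\mu^h_t\to\int\dv_\tau X\,d\mu_t$ boundedly and in measure with respect to
$t$. This identifies $H$ as the mean curvature of $\mu$.

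\step{Step 3: Speed.}
For $j\ge2$, the chain $R_j:=[\id,\Psi]T+\Psi_\#Q$ is a filling of $T+S$ in $K$. Let
$f\ge0$ be bounded and Lipschitz. We apply \eqref{eq:hom} separately on $A$, where
$L\le1+\kappa$, and on $A^c$. Together with Proposition~\ref{prop:proj} and
\eqref{eq:PsiQ}, this gives
\[
\int f\,d\|R_j\|\le(1+\kappa)^{k+1}\int_A(f+4r\Lip f)\rho\,d\|T\|+C_*\eps\Delta
\le\int f\rho\,d\|T\|+C_*\eps\Delta.
\]
Here we used $\int\rho\,d\|T\|\le\Delta$, which follows from \eqref{eq:H}. Let
$R_1:=Q_1$, whose mass is at most $C_*\sqrt h$. The sum of the $R_j$ over
$\lceil s/h\rceil<j\le\lceil t/h\rceil$ is a filling of $T^h(s)+T^h(t)$ of bounded mass. By
\eqref{eq:sum}, any limit point $R$ satisfies
$\int f\,d\|R\|\le\int_s^t\!\int fV\,d\mu$. This is \eqref{eq:speed}.

\step{Step 4: De~Giorgi's inequality.}
Let $X\in C_c^\infty(\R^n\times(0,t);\R^n)$. In the $j$-th step we use the competitor
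$\varphi_\#S$, where $\varphi=\id+hX(\cdot,jh)$. By \eqref{eq:hom},
$\D(\varphi_\#S,S)\le\frac{h^2}2(1+C_*h)\int|X|^2\,d\|S\|$. Together with \eqref{eq:H}, this
gives
\[
\M(T)+\frac1{2h}\int\rho^2\,d\|T\|
\le\M(S)+h\int\Big(\dv_\tau X+\frac12|X|^2\Big)\,d\|S\|+C_*h^2.
\]
We sum over $j\le\lceil t/h\rceil$ and let $h\downarrow0$:
\[
\mu_t(\R^n)+\frac12\int_0^t\!\!\int V^2\,d\mu
+\int\Big(H\cdot X-\frac12|X|^2\Big)\,d\mu\le\M(T_0).
\]
Letting $X\to H$ in $L^2(\mu\llcorner(\R^n\times(0,t)))$ proves \eqref{eq:DG}.
\end{proof}

\section{Weak-strong uniqueness for De~Giorgi type varifold solutions}
\label{sec:uniq}

In this section, constants may depend on the classical solution. We first construct
$\Xi_t$. Choose $r_c\in(0,1)$ such that the nearest point projection $P$ onto $\Sigma_t$
is smooth in $(x,t)$ on the $2r_c$-neighborhood of $\Sigma_t$. There, write
$y=x-P(x,t)$. Let $\mathsf T$ be the tangent plane of $\Sigma_t$ at $P(x,t)$, and let
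$\nabla^\perp$ be the gradient along $\mathsf T^\perp$. Let $O_t:=\{|y|<r_c\}$, and define
\[
f:=\exp\Big(-\frac{|y|^2}{r_c^2-|y|^2}\Big)\ \text{ on }O_t,\qquad f:=0\ \text{ elsewhere}.
\]
Then $0<f\le1-|y|^2/r_c^2$ on $O_t$.

We equip $M$ with the metric induced by $F(\cdot,0)$ and put $p:=F(\cdot,t)^{-1}\circ P$.
The kernel of $Dp$ is $\mathsf T^\perp$. Let $J$ be the Jacobian of $Dp|_{\mathsf T}$. The
Jacobian of $Dp$ on a $k$-plane $\tau$ is then $J\alpha$, where
$\alpha=\alpha(x,t,\tau)\in[0,1]$ is the Jacobian of the orthogonal projection
$\tau\to\mathsf T$. Identifying planes with projections, we have
$|\tau-\mathsf T|^2\le C(1-\alpha)$. Finally, let
\[
\gamma:=f/J,\qquad\Phi_t:=(p,\gamma)\colon O_t\to M\times(0,\infty),\qquad
W:=-J\nabla^\perp\gamma.
\]
The map $\Phi_t$ is proper, its image is bounded, and its $(k+1)$-dimensional Jacobian
is $|W|$. Along each normal fiber, $1/J$ is a constant multiple of
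$\det(I-\mathrm{II}\cdot y)=1-\mathbf H\cdot y+O(|y|^2)$, where $\mathrm{II}$ is the second
fundamental form. Hence $W=\mathbf H$ on $\Sigma_t$.

For a cycle $T$, the image $\Phi_{t\#}T$ is a cycle of codimension one in
$M\times(0,\infty)$. By the constancy theorem, it bounds a unique bounded set $E_t(T)$,
which is the image mod~$2$ of any filling of $T$. We define
\[
\Xi_t(T):=\Hm^{k+1}(E_t(T)).
\]
By slicing, for a.e.\ $(z,\lambda)$ we have $(z,\lambda)\in E_t(T)$ if and only if
$T\cap p^{-1}(z)\cap\{\gamma>\lambda\}$ has an odd number of points. In particular,
$\Xi_t(\Sigma_t)=\int_M1/J=\Hm^k(\Sigma_t)$. The area formula and the homotopy formula
give
\begin{equation}\label{eq:XiLip}
|\Xi_t(T+\p R)-\Xi_t(T)|\le\int|W(\cdot,t)|\,d\|R\|,\qquad
|\Xi_t(T)-\Xi_s(T)|\le C\M(T)|t-s|.
\end{equation}

Next we establish coercivity. Let $G_t$ be the set of points $x\in T\cap O_t$ at which
$\alpha\ge1/2$ and which are the only point of $T\cap O_t$ in their $p$-fiber. Then
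\begin{equation}\label{eq:coer}
\int(1-f\alpha)\,d\|T\|\le\M(T)-\Xi_t(T),\qquad
\Hm^k(T\setminus G_t)\le C\big(\M(T)-\Xi_t(T)\big).
\end{equation}
Indeed, $\Xi_t(T)\le\int_M\max\gamma$ and $\int f\alpha\,d\|T\|=\int_M\sum\gamma$, where the
maximum and the sum run over the $N(z)$ points of $T\cap O_t\cap p^{-1}(z)$. This gives
the first inequality, and with it \eqref{eq:E}. Similarly, $\M(T)\ge\int_M\sum1/J$, so
$\M(T)-\Xi_t(T)\ge c\int_M(N-1)_+$. By the area formula, this controls the part of
$T\cap O_t\cap\{\alpha\ge1/2\}$ lying over $\{N\ge2\}$. On the rest of $T\setminus G_t$ we
have $1-f\alpha\ge1/2$.

We also need an extension of the velocity. Define $Y(x,t)\in\mathsf T$ by
$Y\cdot e=-y\cdot(\p_e\mathbf H)(P(x,t),t)$ for $e\in\mathsf T$. Let $B$ be a smooth, compactly
supported field with $B=W+Y$ on $O_t$. Differentiating the relation
$(x-F(p,t))\perp\mathsf T$ shows that $\p_tp+Dp\,Y=0$. With $D_t:=\p_t+B\cdot\nabla$, we
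thus have on $O_t$
\begin{equation}\label{eq:transp}
D_tp=0,\qquad D_t\log J=-\dv_{\mathsf T}B,\qquad D_tf=O(|y|^2).
\end{equation}
The second identity follows from $D_t(Dp)=-Dp\,\nabla B$. The third follows from
$\frac12D_t|y|^2=y\cdot(B-\mathbf H\circ P)$.

For $e\in\mathsf T$ and $\nu\perp\mathsf T$, we have $e\cdot\p_\nu B+\nu\cdot\p_eB=0$ on
$\Sigma_t$, by the choice of $Y$ and because $W$ is normal along each fiber. (A
condition of this type also appears in the multi-phase part of \cite{HL}.) The diagonal
blocks of $\tau-\mathsf T$ with respect to $\mathsf T\oplus\mathsf T^\perp$ are
$O(|\tau-\mathsf T|^2)$. Therefore
\begin{equation}\label{eq:div}
\dv_\tau B=\dv_{\mathsf T}B+O(|y|^2+1-\alpha)\quad\text{on }O_t.
\end{equation}

\begin{lemma}\label{lem:frozen}
Let $a:=\dv_\tau B+\frac12|B|^2+\frac12|W|^2$. For a fixed cycle $T$ and a.e.\ $t$,
\[
\frac d{dt}\Xi_t(T)\ge\int a\,d\|T\|-C\big(\M(T)-\Xi_t(T)\big).
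\]
\end{lemma}

\begin{proof}
The sets $E_t(T)$ are the time slices of a set $\mathbf E$ of finite perimeter in
$M\times(0,\infty)\times(0,t_*)$. Its reduced boundary is the image mod~$2$ of
$T\times(0,t_*)$ under $\mathbf\Phi(x,t)=(\Phi_t(x),t)$. If $\mathbf n$ is the outer normal, the
divergence theorem shows that $\frac d{dt}\Xi_t(T)$ is the time marginal of
$-\mathbf n_t\,\Hm^{k+1}\llcorner\p^*\mathbf E$.

On $G:=\{(x,t):x\in G_t\}$ the map $\mathbf\Phi$ is injective, and $\mathbf E$ lies below
$\mathbf\Phi(G)$. There, $-\mathbf n_t/\mathbf n_\lambda$ is the slope of the boundary in the
time direction at fixed $z$. This slope is $\p_t\gamma+b\cdot\nabla\gamma$, where $b\in\tau$
is determined by $\p_tp+Dp\,b=0$. The measure $\mathbf n_\lambda\Hm^{k+1}$ pulls back to
$J\alpha\,d\Hm^k\,dt$. Since $\mathbf\Phi$ has bounded derivatives, we obtain for a.e.\ $t$
\[
\frac d{dt}\Xi_t(T)\ge\int_{G_t}J\alpha\,(\p_t\gamma+b\cdot\nabla\gamma)\,d\Hm^k
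-C\Hm^k(T\setminus G_t).
\]
The vector $b-Y$ is normal to $\mathsf T$, and $|b-Y|\le C|y||\tau-\mathsf T|$ on $G_t$. By
\eqref{eq:transp} and \eqref{eq:div},
\begin{align*}
J(\p_t\gamma+b\cdot\nabla\gamma)&=JD_t\gamma-(b-B)\cdot W\\
&=D_tf+f\dv_{\mathsf T}B+|W|^2-(b-Y)\cdot W=a+O(|y|^2+1-\alpha).
\end{align*}
In the last step we also used $|B|^2=|W|^2+O(|y|^2)$. As
$|y|^2+1-\alpha\le C(1-f\alpha)$ and $a$ is bounded, the claim follows from
\eqref{eq:coer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
\step{Step 1: Stability.}
By \eqref{eq:speed} and \eqref{eq:XiLip}, the function $t\mapsto\Xi_t(T(t))$ is
absolutely continuous. For $t'>t$, we split its increment as
\[
\big[\Xi_{t'}(T(t'))-\Xi_{t'}(T(t))\big]+\big[\Xi_{t'}(T(t))-\Xi_t(T(t))\big].
\]
The first bracket is at least $-\int_t^{t'}\!\int(|W|+C(t'-t))V\,d\mu$. To the second we
apply Lemma~\ref{lem:frozen}, whose right-hand side is continuous in time. For a.e.\ $t$,
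the tangent planes of $T(t)$ and $\mu_t$ agree $\|T(t)\|$-a.e., by compatibility. We may
therefore replace $\int a\,d\|T(t)\|$ by $\int a\,d\mu_t$, with an error of at most
$C\E(t)$. Thus, for a.e.\ $t$,
\[
\frac d{dt}\Xi_t(T(t))\ge\int\Big(-|W|V-H\cdot B+\frac12|B|^2+\frac12|W|^2\Big)\,d\mu_t
-C\E(t).
\]
We integrate in time, subtract the result from \eqref{eq:DG}, and complete the squares:
\[
\E(t)+\frac12\int_0^t\!\!\int\big((V-|W|)^2+|H-B|^2\big)\,d\mu
\le\E(0)+C\int_0^t\E(s)\,ds.
\]
Gronwall's lemma gives $\E(t)\le e^{Ct}\E(0)$.

\step{Step 2: Uniqueness.}
If the initial data agree, then $\E\equiv0$. By \eqref{eq:E}, $\mu_t=\|T(t)\|$ and
$\spt T(t)\subset\Sigma_t$. By the constancy theorem, $T(t)=F(M_t,t)$ for a union $M_t$ of
components of $M$. There are finitely many such unions, and they yield distinct
$\F$-continuous families of cycles. Since $T$ is $\F$-continuous, $M_t=M_0=M$.
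\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorems~\ref{thm:conv}(i) and~\ref{thm:uniq}, all subsequential limits agree with
$(\Sigma_t,\|\Sigma_t\|)$ on $[0,t_*]$, so the whole family converges. The masses are
monotone in $t$ and have a continuous limit. Hence they converge uniformly.
\end{proof}

\section{Brakke's inequality}\label{sec:brakke}

We return to the notation of Section~\ref{sec:exist}. Let $j\ge2$, let $h$ be small, and
let $w:=\id-\Psi$. The first lemma replaces the Euler--Lagrange equation. It states that
$w/h$ is weakly close to the mean curvature.

\begin{lemma}\label{lem:EL}
For $X\in C_c^1(\R^n;\R^n)$,
\[
\int(hH_T-w)\cdot X\,d\|T\|\le\frac h2\int|X|^2\,d\|T\|+C_*\eps\Delta.
\]
\end{lemma}

\begin{proof}
Let $\varphi=\id+hX$. The chain $[\Psi,\varphi]T+\Psi_\#Q$ is a filling of
$\varphi_\#T+S$. We estimate $\int\rho\,d\|[\Psi,\varphi]T\|$ by \eqref{eq:hom} on three
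sets.

On $A$ we have $\rho((1-\theta)\Psi+\theta\varphi)\le\theta|w+hX|$ and $L\le1+C_*\eps$.
This part contributes at most $\frac12\int_A|w+hX|^2\,d\|T\|+C_*\eps h\Delta$. The set $A'$
contributes at most $C_*r^2\|T\|(A')\le C_*\eps h\Delta$. On $\{\rho>3r\}$ we have
$\Psi=\id$, and the contribution is at most
$C_*h\int_{\{\rho>3r\}}\rho\,d\|T\|\le C_*hD/r\le C_*\eps D$. Furthermore,
\[
\int\rho\,d\|\Psi_\#Q\|\le\int_{\{\rho>3r\}}\rho\,d\|Q\|+Cr\|Q\|(A').
\]
On the other hand, \eqref{eq:cut} with $\phi=\frac12\min\{\rho,r\}^2$ gives
\[
D\ge\frac12\int_A\rho^2\,d\|T\|+\int_{\{\rho>3r\}}\rho\,d\|Q\|.
\]
Since $|w|\le(1+\kappa)\rho$ and $\int_{A^c}|w|\,d\|T\|\le C\eps\Delta$, we arrive at
\[
\D(\varphi_\#T,S)-D\le h\int w\cdot X\,d\|T\|+\frac{h^2}2\int|X|^2\,d\|T\|+C_*\eps h\Delta.
\]
The claim follows from the minimality of $T$ and the expansion
$\M(\varphi_\#T)\le\M(T)-h\int H_T\cdot X\,d\|T\|+C_*h^2\M(T)$.
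\end{proof}

We now localize Step~4 of the proof of Theorem~\ref{thm:conv}(i). The cut in
\eqref{eq:cutU} is too expensive for this purpose, because the slice of $Q$ contributes
at leading order. We therefore collapse $Q$ with the help of $\Psi$ before cutting.

Fix a smooth $\psi\colon\R\to[0,1]$ with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on
$[1,\infty)$. For $\phi\ge0$ and $\sigma>0$, let
\[
\psi_\lambda:=\psi\Big(\frac{\phi-\lambda}\sigma\Big),\qquad
\phi_\sigma:=\int_0^\infty\psi_\lambda\,d\lambda,\qquad\text{so that }
\phi-\sigma\le\phi_\sigma\le\phi.
\]

\begin{lemma}\label{lem:loc}
Let $0\le\phi\in C_c^2(\R^n)$ with $\Lip\phi\le1$, let $X\in C_c^1(\R^n;\R^n)$, and let
$\sigma>0$. Then, with $C_*$ also depending on $\sigma$,
\begin{align*}
\int\phi\,d\|T\|-\int\phi\,d\|S\|\le{}&\int\Big(\nabla\phi\cdot w-\frac h2\phi|H_T|^2\Big)\,d\|T\|\\
&-h\int\phi_\sigma\Big(H_S\cdot X-\frac12|X|^2\Big)\,d\|S\|+C_*\eps\Delta.
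\end{align*}
\end{lemma}

\begin{proof}
\step{Step 1: Collapsing.}
For $\lambda>0$, define
\[
\zeta:=\min\Big\{1,\Big(5+\frac{\phi-\lambda}r\Big)_+\Big\},\qquad
\Psi_\lambda:=\id-\zeta^2w,\qquad Z_\lambda:=\{|\phi-\lambda|\le5r\}.
\]
The map $\Psi_\lambda$ fixes $S$ and satisfies $\Lip\Psi_\lambda\le C$ and
$\rho\circ\Psi_\lambda\le3\rho$. Recall that $|w|\le4r$. Hence the conditions
$\phi\circ\Psi_\lambda>\lambda$ and $\phi\circ\Psi>\lambda$ are equivalent, and they imply
$\Psi_\lambda=\Psi$. On $\{\phi\circ\Psi\le\lambda\}\setminus Z_\lambda$, the map $\Psi_\lambda$ is
locally the identity.

In $A$ we use the coordinates of Proposition~\ref{prop:proj}(b), in which $w$ is
vertical. The differential of $\Psi_\lambda$ maps $e=(e',e'')$ to
\[
\big(e',\ (1-\zeta^2)e''+\zeta^2Du\,e'-2\zeta(\nabla\zeta\cdot e)w\big).
\]
By convexity, the square of the second component is at most
\[
(1-\zeta^2)|e''|^2+|\zeta Du\,e'-2(\nabla\zeta\cdot e)w|^2
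\le|e''|^2+C(\kappa^2+\rho^2/r^2)|e|^2.
\]
Thus the Jacobian of $\Psi_\lambda$ on any $k$-plane is at most $1+g$, where
$g:=C(\kappa+\rho^2/r^2)$ on $A$ and $g:=C$ on $A^c$. By \eqref{eq:H} and
Proposition~\ref{prop:proj},
\begin{equation}\label{eq:g}
r\int g\,d\|T\|\le C\big(\kappa r\M(S)+D/r+r\|T\|(A^c)\big)\le C\eps\Delta.
\end{equation}

\step{Step 2: The competitor.}
Let
\[
Q_\lambda:=\Psi_{\lambda\#}\big(Q\llcorner\{\phi\circ\Psi\le\lambda\}\big)
=\Psi_{\lambda\#}Q+(\Psi_\#Q)\llcorner\{\phi>\lambda\}.
\]
For a.e.\ $\lambda$, the slicing formula for the fixed chain $\Psi_\#Q$ gives
\[
T_\lambda:=S+\p Q_\lambda=\Psi_{\lambda\#}\big(T\llcorner\{\phi\circ\Psi\le\lambda\}\big)
+S\llcorner\{\phi>\lambda\}+\langle\Psi_\#Q,\phi,\lambda\rangle.
\]
By Step~1,
\begin{align*}
\M(T_\lambda)&\le\|T\|(\{\phi\circ\Psi\le\lambda\})+\int_{Z_\lambda}g\,d\|T\|
+\|S\|(\{\phi>\lambda\})+\M\langle\Psi_\#Q,\phi,\lambda\rangle,\\
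\D(T_\lambda,S)&\le\int_{\{\phi\le\lambda\}}\rho\,d\|Q\|+C\int_{Z_\lambda}\rho\,d\|Q\|.
\end{align*}
The diffeomorphism $\varphi_\lambda:=\id+h\psi_\lambda X$ is the identity outside
$\{\phi>\lambda\}$, and in this set $T_\lambda$ coincides with $S$. Hence
\begin{align*}
\M(\varphi_{\lambda\#}T_\lambda)&\le\M(T_\lambda)-h\int\psi_\lambda H_S\cdot X\,d\|S\|+C_*h^2\M(S),\\
\D(\varphi_{\lambda\#}T_\lambda,S)&\le\D(T_\lambda,S)
+\frac{h^2}2\int\psi_\lambda|X|^2\,d\|S\|+C_*h^3\M(S).
\end{align*}
For the second estimate we used \eqref{eq:tri}, \eqref{eq:hom}, and
$\psi_\lambda^2\le\psi_\lambda$.

\step{Step 3: Conclusion.}
We compare $T$ with $\varphi_{\lambda\#}T_\lambda$ and integrate over
$\lambda\in(0,\max\phi)$. Each point belongs to $Z_\lambda$ for a set of $\lambda$ of length
at most $10r$. By \eqref{eq:g}, \eqref{eq:PsiQ}, and $r\le\eps$, we obtain
\[
\int\phi\circ\Psi\,d\|T\|+\frac1h\int\phi\rho\,d\|Q\|\le\int\phi\,d\|S\|
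-h\int\phi_\sigma\Big(H_S\cdot X-\frac12|X|^2\Big)\,d\|S\|+C_*\eps\Delta.
\]
For the first term, we use $\phi\circ\Psi\ge\phi-\nabla\phi\cdot w-C_*|w|^2$ and
$\int|w|^2\,d\|T\|\le8D\le8\eps\Delta$. For the second, we apply \eqref{eq:cut} to
$\phi\rho^2/2$. By \eqref{eq:H}, \eqref{eq:Q}, and $\sqrt h\le\eps$, this gives
\[
\frac h2\int\phi|H_T|^2\,d\|T\|\le\frac1{2h}\int\phi\rho^2\,d\|T\|
\le\frac1h\int\phi\rho\,d\|Q\|+C\eps\Delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}(ii)]
Let $v^h(\cdot,t):=w_j/h$ for $j=\lceil t/h\rceil\ge2$, and $v^h:=0$ otherwise. Since
$|v^h|\le2V^h$, we may assume that $v^h\mu^h\overset{*}{\rightharpoonup}v\mu$ with
$v\in L^2(\mu;\R^n)$. For $X\in C_c^\infty(\R^n\times(0,\infty);\R^n)$, we sum
Lemma~\ref{lem:EL} over $j$ and use \eqref{eq:sum}. In the limit,
\[
\int(H-v)\cdot X\,d\mu\le\frac12\int|X|^2\,d\mu.
\]
Replacing $X$ by $\pm\theta X$ and letting $\theta\downarrow0$ shows that $v=H$.

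Now fix $0\le s<t$ and $\phi$. By homogeneity, we may assume $|\nabla\phi|\le1$. Let
$X\in C_c^\infty(\R^n\times(s,t);\R^n)$. We apply Lemma~\ref{lem:loc} to $\phi(\cdot,jh)$ and
$X(\cdot,jh)$, and we sum by parts over $\lceil s/h\rceil<j\le\lceil t/h\rceil$. If the step
$j=1$ occurs, it contributes at most $C_*\sqrt h$, by \eqref{eq:cut} and
\eqref{eq:holder}. Letting $h\downarrow0$ at fixed $\sigma$, we obtain
\begin{multline*}
\int\phi(\cdot,t)\,d\mu_t-\int\phi(\cdot,s)\,d\mu_s\\
\le\int_s^t\!\!\int\Big(\p_t\phi+\nabla\phi\cdot H-\frac12\phi|H|^2
-\phi_\sigma\Big(H\cdot X-\frac12|X|^2\Big)\Big)\,d\mu.
\end{multline*}
We conclude by letting first $\sigma\downarrow0$ and then $X\to H$ in $L^2$.
\end{proof}

\end{document}
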